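\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=magenta,citecolor=blue]{hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

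\begin{document}
\title{A specialisation theorem for Beilinson--Bloch heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth projective family over a number field and finitely many primitive, homologically trivial cycles on it, of any codimension. When the base is a projective space, we prove that the Beilinson--Bloch height on the fibre at a rational point $b$ is the geometric height times $h(b)$, plus a term which has a limiting distribution. If the cycles have no constant part, Beilinson's Hodge index conjecture follows for their specialisations outside a set of density zero, wherever the height is defined. Over an arbitrary base and for non-degenerate cycles, we prove a height inequality on a Zariski open set, up to the contribution of finitely many primes. Neither result requires the family to be related to curves or abelian varieties.
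\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $k\subset\bC$ be a number field, let $B$ be a smooth projective geometrically connected $k$-variety of dimension $n\geq 1$, and put $K=k(B)$. Let $X$ be a smooth projective $K$-scheme of pure dimension $d$, with an ample class $L$. Chow groups have rational coefficients, and $\CH^i(X)^0$ denotes the homologically trivial classes. For $2i\leq d+1$, fix a finite-dimensional subspace
\[\Gamma\subset \CH^i(X)^0\]
of primitive classes, that is, classes killed by $L^{d+2-2i}$. Fix also a Euclidean norm on $\Gamma_\bR$.

These data extend to a smooth projective family $f\colon\cX\to U$ over a dense open subset $U$ of $B$, so each $z\in\Gamma$ has a specialisation $z_b$ at every $b\in U(\bar k)$. The height pairing of Beilinson and Bloch \cite{Bei87,Blo84} gives a real number
\[q_b(z)=(-1)^i\langle z_b,L^{d+1-2i}z_b\rangle .\]
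Beilinson's Hodge index conjecture \cite[\S5]{Bei87} asserts that $q_b(z)>0$ whenever $z_b\neq0$. For $i=1$ this is the positivity of the N\'eron--Tate height. In higher codimension very little is known.

The definition of $q_b(z)$ is itself subject to a condition at the places of bad reduction of the fibre. We use Beilinson's $\ell$-adic construction, recalled in \S\ref{local}. It always applies if $z_b=0$. It applies to all cycles if the fibre satisfies the weight-monodromy conjecture, as do abelian varieties, products of curves and complete intersections \cite{Scz12}.

There is also a height pairing over the function field $K$, due to Beilinson for $n=1$ and extended to all $n$ by R\"ossler--Szamuely \cite{RS22} and Kahn \cite{Kah24}. For $B=\bP^n_k$, write $q_K$ for the analogue of $q_b$ given by Beilinson's pairing over a general line; see \eqref{qK}. Put $\bV=R^{2i-1}f_*\bQ(i)$. We say that $\Gamma$ has \emph{no constant part} if the cycle class map $\Gamma\to H^1(U(\bC),\bV)$ is injective. For $i=1$, this means that $\Gamma$ injects into the Lang--N\'eron group of the Picard variety of $X$, tensored with $\bQ$.

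Let $h$ be the absolute logarithmic height, and let $\cQ$ be the space of quadratic forms on $\Gamma_\bR$.

\begin{thm}\label{density}
Assume that $B=\bP^n_k$. For $U$ small enough, there are a map $E\colon U(k)\to\cQ$ and a probability measure $\nu$ on $\cQ$ such that
\begin{enumerate}[label={\rm(\alph*)}]
\item $q_b(z)=q_K(z)\,h(b)+E_b(z)$ whenever $q_b(z)$ is defined;
\item the forms $E_b$ are equidistributed with respect to $\nu$ when the points $b$ are ordered by height;
\item if $\Gamma$ has no constant part, then $q_K$ is positive definite, and for $b$ in a set of density one we have
\[q_b(z)\geq\tfrac12\,q_K(z)\,h(b)>0\]
for every non-zero $z\in\Gamma$ such that $q_b(z)$ is defined.
\end{enumerate}
\end{thm}

(As $X$ need not be geometrically connected, the theorem applies to any base, at the closed points lying above $\bP^n(k)$ under a finite map to $\bP^n_k$.)

Now let $B$ be arbitrary. After shrinking $U$ and blowing up $B$, we assume that $D=B\setminus U$ is a strict normal crossing divisor, and $h$ denotes the height attached to an ample divisor. Given a finite set $\Sigma$ of prime numbers, let $q_b^\Sigma$ be the sum of the local terms of $q_b$ at the places not above $\Sigma$, the archimedean ones included. Let $m_\Sigma(b)\geq0$ be the sum of the local heights of $b$ with respect to $D$ at the places above $\Sigma$.

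The normal function $\nu_z$ of $z\in\Gamma$ is a section of a flat bundle of real tori. Its derivative $\nabla\nu_z$ is a closed $1$-form on $U(\bC)$ with values in $\bV_\bR$, and is defined for $z\in\Gamma_\bR$ by linearity. We call $\Gamma$ \emph{non-degenerate} if, for every non-zero $z\in\Gamma_\bR$, the map $\nabla\nu_z\colon T_bU\to\bV_{\bR,b}$ is injective for some $b\in U(\bC)$. When $n=1$, this holds as soon as $\Gamma$ has no constant part.

\begin{thm}\label{open}
For $U$ small enough, there is a finite set of primes $\Sigma$ such that $q_b^\Sigma$ is defined on all of $\Gamma$ for every $b\in U(\bar k)$. If $\Gamma$ is non-degenerate, there are moreover a dense open subset $U'\subset U$ and constants $\epsilon,C>0$ such that
\begin{enumerate}[label={\rm(\alph*)}]
\item for all $b\in U'(\bar k)$ and all $z\in\Gamma_\bR$,
\[q_b^\Sigma(z)\geq\bigl(\epsilon\,h(b)-C\,m_\Sigma(b)-C\bigr)\,|z|^2;\]
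\item given $R>0$, for all but finitely many $b\in U'(\bar k)$ with $[k(b):\bQ]\leq R$ and $m_\Sigma(b)\leq R$, the map $\Gamma\to\CH^i(\cX_b)$ is injective, and $q_b(z)\geq\frac\epsilon2h(b)|z|^2$ whenever $q_b(z)$ is defined.
\end{enumerate}
\end{thm}

In particular, (b) applies to the integral points of bounded degree on any model of $U$.

The first motivation is the work of Kahn and Liu \cite{KL24}. They specialise Lang--N\'eron groups to hyperplane sections, in order to prove a Hodge index theorem for Kahn's pairing when $i=1$ and to revisit N\'eron's specialisation theorem. Theorem \ref{density} specialises all the way down to number fields, in every codimension, and shows that the geometric pairing is the leading term of the arithmetic one. Since $z_b=0$ implies $q_b(z)=0$, it also proves N\'eron's theorem for cycles without Hilbert's irreducibility theorem. For $i=n=1$, sharper statements are due to Silverman \cite{Sil83} and Tate \cite{Tat83}. For $i=1$ and $n>1$, see Wong \cite{Won14} and Biesel, Holmes and de Jong \cite{BHJ17}.

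The second motivation is the work of Gao and Zhang \cite{GZ24}, which is the closest to Theorem \ref{open}. They prove a height inequality on an open subset of $\cM_g$ for the Gross--Schoen and Ceresa cycles, whose heights can be expressed through invariants of curves. No such expression is available for a general family. For sections of abelian schemes, see Ge \cite{Ge24} and Barroero, Capuano, Ge and Tropeano \cite{BCGT26}. Our way of obtaining uniformity in $z$ goes back to Habegger \cite{Hab09}.

These results fall short of Beilinson's conjecture in two ways. They only concern cycles which come from the generic fibre, and they say nothing about a fibre chosen in advance. In addition, because of the term $m_\Sigma$, Theorem \ref{open} does not recover the full strength of \cite{GZ24} for the cycles treated there; see Remark \ref{rmk}.

The method is to identify the local term at every good prime with a singularity exponent of the archimedean local term, by Abhyankar's lemma. Hodge-theoretic positivity at one complex place then controls all these primes at once. For Theorem \ref{density} we combine this with a sieve. For Theorem \ref{open} we use multiplier ideals to construct a rational function which bounds all the local terms from below, and we apply the product formula to it. The use of multiplier ideals for singular metrics of this kind is inspired by \cite{BBHJ22}.

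\section{Auxiliary results}

\subsection{Local indices}\label{local}
The following construction is that of \cite[\S\S2--4]{Bei87}; see also \cite{Hai90,Sch94}. By the moving lemma, we can represent $z$ and $(-1)^iL^{d+1-2i}z$ by cycles which depend linearly on $z\in\Gamma$, in such a way that the total supports $Y$ and $Y'$ of the two families are disjoint. We shrink $U$ so that these properties persist in every fibre.

After shrinking $U$ again, a subquotient of $H^{2i-1}(\cX_b\setminus Y_b,Y'_b)(i)$ is the fibre of a local system $\bE$ on $U$, with a filtration $W_{-2}\subset W_{-1}\subset\bE$ such that
\[\bE/W_{-1}=\Gamma,\qquad W_{-1}/W_{-2}=\bV,\qquad W_{-2}=\Gamma^\vee(1).\]
It has $\ell$-adic realisations, and its Betti realisation is an admissible variation of mixed Hodge structure \cite{SZ85}. For $z\in\Gamma$, pull-back along $z$ and push-out along evaluation at $z$ give a biextension $\bE_z$, with graded pieces $\bQ$, $\bV$ and $\bQ(1)$.

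Consider a point of $U$ with values in a henselian discretely valued field of residue characteristic $\neq\ell$, or a holomorphic map from a punctured disc to $U(\bC)$ which extends to a map to $B(\bC)$. It determines a logarithm of monodromy $N$ on a fibre of $\bE$. We say that $z$ is \emph{regular} if the two extensions $\bE_z/W_{-2}$ and $W_{-1}\bE_z$ split as $N$-modules. In that case the generator of the top piece has a lift $e$ with $Ne\in W_{-2}(-1)$, and the number
\[\mu(z)=Ne\]
does not depend on $e$. The regular elements form a subspace of $\Gamma$, on which $\mu$ is a quadratic form. The sign is normalised so that $\mu$ is the intersection number in the case of good reduction. In the $\ell$-adic case $\mu(z)$ lies in $\bQ_\ell$, and is conjecturally rational. We make it rational by applying a fixed $\bQ$-linear retraction $\bQ_\ell\to\bQ$. Nothing below depends on the choice of this retraction.

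Let $F$ be a finite extension of $k$ and let $b\in U(F)$. For a place $v$ of $F$, put $n_v=[F_v:\bQ_v]/[F:\bQ]$, and let $|\cdot|_v$ extend the usual absolute value of $\bQ_v$. For finite $v$ with uniformiser $\pi_v$, put $l_v=-\log|\pi_v|_v$. To fix ideas we take $\ell=2$ at odd places and $\ell=3$ at even ones. If $z$ is regular at $v$, set
\[q_{b,v}(z)=\mu(z)\,l_v .\]
For an archimedean place $v$, given by $\sigma\colon F\to\bC$, set $q_{b,v}(z)=g_z(\sigma b)$, where $g_z$ is the real period of the biextension $\bE_z$. This is a smooth function on the complex points of $U$, quadratic in $z$.

We say that $q_b(z)$ is \emph{defined} if $z$ is regular at all finite places, and then
\[q_b(z)=\sum_v n_v\,q_{b,v}(z).\]
This number depends only on the class $z_b$. If $z_b=0$, both extensions split, so $q_b(z)$ is defined, and it vanishes by the product formula.

It is convenient to extend $q_{b,v}$ to an element of $\cQ$ in all cases, by composing it with the orthogonal projection of $\Gamma_\bR$ onto the real span of the regular elements. We keep the same notation for the extension.

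\subsection{Hodge theory}
We normalise $dd^c$ by $dd^c\log|\tau|=\delta_0$. By Griffiths transversality, $\nabla\nu_z=\theta_z+\overline{\theta_z}$, where $\theta_z$ is a $(1,0)$-form with values in the Hodge component of type $(-1,0)$ of the primitive part of $\bV$. The following facts hold for every complex embedding of $k$.

\begin{thm}\label{hodge}
\begin{enumerate}[label={\rm(\roman*)}]
\item Let $\gamma$ be a holomorphic map from a disc to $B(\bC)$ which sends the punctured disc to $U(\bC)$. Then every $z\in\Gamma$ is regular for $\gamma$, and
\[g_z(\gamma(\tau))=-\mu(z)\log|\tau|+O(1)\qquad(\tau\to0).\]
\item On $U(\bC)$, the form $\omega_z=dd^cg_z$ is semipositive. Its hermitian form is $\xi\mapsto c\,\|\theta_z(\xi)\|^2$, where $\|\cdot\|$ is the Hodge norm and $c>0$ is a constant.
\end{enumerate}
\end{thm}

\begin{proof}
Let $M_\bullet$ be the relative monodromy filtration of $\bE_z/W_{-2}$, which exists by admissibility. If $e\in M_0$ lifts the generator, then $Ne$ lies in $M_{-2}\bV$, which is contained in the image of $N$ on $\bV$. So this extension splits, and the other one splits by duality. The estimate in (i) is a theorem of Lear \cite{Lea90}; see \cite[\S5]{Pea06} and \cite{BP19}. Assertion (ii) is Hain's formula for the curvature of the biextension metric \cite{Hai90,Hai13}, see also \cite{PP19}. The factor $(-1)^i$ is the sign in the Hodge--Riemann relations.
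\end{proof}

Both formulas are quadratic in $z$, so they hold for $z\in\Gamma_\bR$.

\subsection{Abhyankar's lemma}
\begin{lem}\label{abh}
Let $R$ be a strictly henselian regular local ring in which $\ell$ is invertible, and let $t_1,\dots,t_r$ be part of a regular system of parameters. Consider a lisse $\ell$-adic sheaf on $\Spec R[1/t_1\cdots t_r]$, tamely ramified along the divisors $t_j=0$, with logarithms of monodromy $N_1,\dots,N_r$. Let $R\to R'$ be a local homomorphism to a strictly henselian discrete valuation ring, in which $t_j$ has finite valuation $m_j$. Then the logarithm of monodromy of the pull-back is $\sum m_jN_j$.
\end{lem}

\begin{proof}
By \cite[XIII, \S5]{SGA1}, the tame fundamental group is a product of $r$ copies of $\prod_{p'}\bZ_{p'}(1)$, where $p'$ runs over the primes invertible in $R$. It is described by the roots of the $t_j$. Hence the inertia group of $R'$ maps to the $j$-th factor by $m_j$ times the tame character.
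\end{proof}

Let $\cB$ be a smooth scheme over $\cO_k[1/\Sigma]$, where $2,3\in\Sigma$, and let $\cD=\sum_j\cD_j$ be a relative strict normal crossing divisor on it. Suppose that $\cB\setminus\cD$ has generic fibre $U$ and that $\bE$ is lisse on it, compatibly with base change. Such a situation is obtained from its generic fibre by enlarging $\Sigma$, once $U$ is small enough.

A \emph{stratum of type $J$} is an irreducible component $S$, over $k$, of the locus which lies on $D_j$ for $j\in J$ and on no other component of $D$. For $m=(m_j)_{j\in J}$ with positive integer entries, put $|m|=\sum m_j$. Let $\mu_{S,m}$ be the form $\mu$ attached to $\sum m_jN_j$, where the $N_j$ are taken at the generic point of $S$. For $J=\emptyset$ it is zero.

\begin{lem}\label{good}
All of $\Gamma$ is regular for $\sum m_jN_j$, and $\mu_{S,m}$ is rational before any retraction is applied. Moreover:
\begin{enumerate}[label={\rm(\roman*)}]
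\item if a disc $\gamma$ as in Theorem \ref{hodge} is centred on $S$ and meets $D_j$ with order $m_j$, then its form $\mu$ is $\mu_{S,m}$;
\item let $v\nmid\Sigma$ be finite, and let $b\in U(F_v)$ extend to an integral point of $\cB$. Suppose that it meets exactly the $\cD_j$ with $j\in J$, with orders $m_j$, and let $S$ be the stratum of type $J$ whose closure contains its reduction. Then all of $\Gamma$ is regular at $v$, and $q_{b,v}=\mu_{S,m}\,l_v$.
\end{enumerate}
\end{lem}

\begin{proof}
The ramification along $\cD_j$ is tame, because the generic point of $\cD_j$ has characteristic $0$. The reduction of $b$ and the centre of $\gamma$ are both specialisations of the generic point of $S$. So at all three points the operators $N_j$ are the same, up to an isomorphism of fibres which respects the filtration and the two extreme graded pieces. By Lemma \ref{abh}, the monodromy is $\sum m_jN_j$ in both (i) and (ii). Regularity and rationality now follow from Theorem \ref{hodge}(i) and the comparison of Betti and $\ell$-adic cohomology.
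\end{proof}

The next lemma is a variant of a theorem of Kisin \cite{Kis99}. It is all that we shall know at the primes of $\Sigma$.

\begin{lem}\label{const}
Let $F_v$ be a finite extension of a non-archimedean completion of $k$. Then $b\mapsto q_{b,v}\in\cQ$ is locally constant on $U(F_v)$.
\end{lem}

\begin{proof}
Fix $b$. Let $\tilde U\to U$ be a finite \'etale cover on which the monodromy group of $\bE$ is pro-$\ell$. Then $b$ lifts to a point $\tilde b$ over a finite extension $F'$ of $F_v$. By N\'eron's smoothening \cite[\S3.1]{BLR90}, there is a smooth model $\cW$ of $\tilde U_{F'}$ over $\cO_{F'}$ to which $\tilde b$ extends. The points of $U(F_v)$ close to $b$ lift to integral points of $\cW$ with the same reduction as $\tilde b$.

Since the monodromy is pro-$\ell$, the sheaf is tamely ramified along the special fibre of $\cW$. Apply Lemma \ref{abh} with $r=1$ and $t_1$ a uniformiser of $F'$. It shows that all these points have the same operator $N$, up to an isomorphism as in the previous proof. They therefore have the same regular elements and the same form $\mu$.
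\end{proof}

\subsection{Multiplier ideals}
For a plurisubharmonic function $\varphi$, let $\cI(\varphi)$ be the sheaf of holomorphic germs $\phi$ such that $|\phi|^2e^{-2\varphi}$ is integrable. If $P$ is a prime divisor on a modification, let $\ord_P\varphi$ be the generic Lelong number of the pull-back of $\varphi$ along $P$, and let $A(P)>0$ be the log discrepancy.

\begin{thm}\label{mult}
\begin{enumerate}[label={\rm(\roman*)}]
\item {\rm(Darvas--Xia \cite[Theorem 1.1]{DX24})} Let $H$ be a line bundle on a projective manifold of dimension $n$, with a singular metric whose local weights $\varphi$ are plurisubharmonic. Then $n!\,s^{-n}h^0(H^{\otimes s}\otimes\cI(s\varphi))$ has a limit as $s\to\infty$, and this limit is at least the non-pluripolar mass $\int(dd^c\varphi)^n$.
\item {\rm(Boucksom--Favre--Jonsson, Guan--Zhou; see \cite[Theorem B.5]{BBJ21})} Let $\phi$ be holomorphic and $\varphi$ plurisubharmonic on an open subset of a projective manifold. Suppose that there is $\eta>0$ with $\ord_P\phi+A(P)\geq(1+\eta)\ord_P\varphi$ for all $P$ whose centre meets this open set. Then $\phi$ is a section of $\cI(\varphi)$.
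\end{enumerate}
\end{thm}

\section{Proof of Theorem \ref{density}}
Shrink $U$ so that its complement $D$ is a hypersurface, with irreducible components $D_j=\{F_j=0\}$ over $k$. Let $\cZ\subset\bP^n_{\cO_k}$ be the closure of the singular locus of $D$; it has codimension at least $2$. For $\Sigma$ large enough, the forms $F_j$ have unit content outside $\Sigma$, and Lemma \ref{good} applies to $\cB=\bP^n_{\cO_k[1/\Sigma]}\setminus\cZ$.

Let $\mu_j$ be the form $\mu$ of a disc transverse to $D_j$ at a smooth point of $D$. Beilinson's geometric height over a curve is the sum of the local indices \cite[\S\S1--2]{Bei87}. On a general line it is therefore
\begin{equation}\label{qK}
q_K=\sum_j(\deg F_j)\,\mu_j .
\end{equation}

The proof has three parts.

\subsection{The error term}
For $b=(b_0:\dots:b_n)\in U(k_v)$, put
\[\lambda_{j,v}(b)=\log\frac{\max_r|b_r|_v^{\deg F_j}}{|F_j(b)|_v},\qquad
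e_v(b)=q_{b,v}-\sum_j\lambda_{j,v}(b)\,\mu_j\in\cQ .\]
The map $e_v$ is continuous on $U(k_v)$; for finite $v$ this is Lemma \ref{const}. By Lemma \ref{good}(ii),
\begin{equation}\label{vanish}
e_v(b)=0\quad\text{if $v\nmid\Sigma$ is finite and the reduction of $b$ is not on $\cZ$.}
\end{equation}
Hence, for $b\in U(k)$, the sum $E_b=\sum_vn_ve_v(b)$ has finitely many non-zero terms. The product formula gives $\sum_vn_v\lambda_{j,v}(b)=(\deg F_j)h(b)$. Together with \eqref{qK}, this proves (a).

\subsection{The limiting distribution}
We need two counting results for the points of $\bP^n(k)$ ordered by height. First, for any finite set of places, they are equidistributed in $\prod_v\bP^n(k_v)$ with respect to the product of the Tamagawa probability measures $\tau_v$ \cite{Pey95}. Second, the upper density of those which meet $\cZ$ at some place of norm greater than $y$ tends to $0$ as $y\to\infty$. This is Ekedahl's sieve; see \cite[\S3]{BBL16}.

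Let $E^y$ be the sum of the $n_ve_v$ over the archimedean places, the places above $\Sigma$ and the places of norm at most $y$. It is continuous outside a closed set of measure zero. By the first result, the forms $E^y_b$ are equidistributed with respect to the law $\nu_y$ of $E^y$.

By \eqref{vanish}, we have $\tau_v(e_v\neq0)=O((\mathrm{N}v)^{-2})$. By the Borel--Cantelli lemma, $\sum_vn_ve_v$ is almost surely a finite sum for the measure $\prod_v\tau_v$, so $\nu_y$ converges to its law $\nu$. Finally, by \eqref{vanish} and the second result, $E_b=E_b^y$ outside a set whose upper density tends to $0$ with $1/y$. This proves (b).

\subsection{End of proof}
Let $z\in\Gamma_\bR$, and let $\Lambda$ be a complex line which meets $D$ transversally at smooth points. Let $p\in\Lambda\cap D_j$, with local coordinate $\tau$. By Theorem \ref{hodge}, the function $g_z+\mu_j(z)\log|\tau|$ is bounded and subharmonic on a punctured neighbourhood of $p$. It therefore extends to a subharmonic function whose Laplacian has no mass at $p$. The current $dd^cg_z$ has total mass zero on $\Lambda$, whence
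\[q_K(z)=\int_{\Lambda\cap U}\omega_z\geq0 .\]

If $q_K(z)=0$, then $\theta_z$ vanishes along every such line, so $\nabla\nu_z=0$. This form represents the class of $z$ in $H^1(U(\bC),\bV_\bR)$. Thus $q_K$ is positive definite when $\Gamma$ has no constant part.

By (b), the set of $b$ with $\|E_b\|>R$ has upper density tending to $0$ as $R\to\infty$. The points of bounded height have density zero. So $-\frac12h(b)q_K\leq E_b$ on a set of density one, and (c) follows from (a). \qed

\section{Proof of Theorem \ref{open}}
Choose $\Sigma$ so that $(B,D)$ has a projective model $(\cB,\cD)$ as in Lemma \ref{good}. Part (ii) of that lemma shows that $q_b^\Sigma$ is always defined. From now on, $\Gamma$ is non-degenerate.

Choose a smooth very ample divisor $M$ on $B$ which contains no stratum, and let $\cM$ be its closure in $\cB$. We may take $h=h_M$, normalised so that $h\geq0$. Let $\lambda_{D,v},\lambda_{M,v}\geq0$ be local heights, given by $\cD$ and $\cM$ at the finite places outside $\Sigma$. Then $m_\Sigma(b)=\sum_{v\mid\Sigma}n_v\lambda_{D,v}(b)$, and there is $C_0$ with
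\begin{equation}\label{hD}
h_D\leq C_0(h+1).
\end{equation}

Locally, we write $t_j$ for an equation of $D_j$, $t=\prod t_j$ for an equation of $D$, and $u$ for an equation of $M$. For a stratum $S$ and a weight $m$, let $v_{S,m}$ be the monomial valuation of $K$, centred at the generic point of $S$, with $v_{S,m}(t_j)=m_j$. We use the following observation twice.

\begin{lem}\label{monomial}
Let $R$ be a local ring of $\cB$, or of a complex fibre of $\cB$, and let $\fp=(t_j)_{j\in J}$ be the ideal of a stratum $S$ in $R$. Let $w$ be a valuation, non-negative on $R$, with $w(t_j)=m_j>0$ for $j\in J$. Then $w(\phi)\geq v_{S,m}(\phi)$ for all $\phi\in R$.
\end{lem}

\begin{proof}
Let $I$ be the ideal generated by the monomials $\prod t_j^{\alpha_j}$ with $\sum\alpha_jm_j\geq v_{S,m}(\phi)$. The $t_j$ form a regular sequence, so $R/I$ is a successive extension of copies of $R/\fp$. Hence $IR_\fp\cap R=I$. By definition $\phi\in IR_\fp$, so $\phi\in I$.
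\end{proof}

In \S\S\ref{psh}--\ref{arch}, we fix a non-zero $z\in\Gamma_\bR$ and drop it from the notation. Constants may depend on $z$.

\subsection{A positive current}\label{psh}
Let $a$ be a positive integer which exceeds the index $\mu$ of a disc transverse to any component of $D$. For any complex embedding of $k$, put locally
\[\varphi=g+a\log|t| .\]
By Theorem \ref{hodge}, this function is plurisubharmonic off $D$, and it tends to $-\infty$ along each disc transverse to the smooth part of $D$. The maximum principle on these discs shows that it is locally bounded above there. Hence it extends plurisubharmonically across the smooth part of $D$, and then across the singular locus, which has codimension $2$.

The functions $\varphi$ are thus the weights of a singular metric on $\cO(aD)$, whose curvature is a positive current $T$ equal to $\omega$ on $U$. They are locally bounded above. By Theorem \ref{hodge}(i) and Lemma \ref{good}(i), we deduce that
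\begin{equation}\label{upper}
g\leq a\lambda_D+O(1),\qquad \mu_{S,m}\leq a|m| .
\end{equation}

\subsection{An auxiliary function}
For $s\geq1$, let $W_s$ be the $k$-vector space of functions $\Phi\in H^0(B,\cO(saD))$ such that
\begin{equation}\label{val}
v_{S,m}(\Phi)\geq-s\mu_{S,m}-|m|\qquad\text{for all $S$ and $m$.}
\end{equation}
These conditions say that $\Phi$ is a section of certain subsheaves, so they commute with extension of scalars to $\bC$.

We claim that $W_s\otimes_k\bC$ contains $H^0(B_\bC,\cO(saD)\otimes\cI(s\varphi))$. Indeed, a function $\Phi$ in the latter space is such that $|\Phi|^2e^{-2sg}$ is integrable. Near a point of $S(\bC)$, choose coordinates $(t_1,\dots,t_r,x)$, where $J=\{1,\dots,r\}$, and substitute
\[(\tau,c_2,\dots,c_r,x)\longmapsto(\tau^{m_1},c_2\tau^{m_2},\dots,c_r\tau^{m_r},x).\]
This map has finite degree, and its Jacobian is $m_1\tau^{|m|-1}$. For almost all $(c,x)$, the order of $\Phi$ at $\tau=0$ is $v_{S,m}(\Phi)$, and $g=-\mu_{S,m}\log|\tau|+O(1)$. By Fubini's theorem, the function
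\[|\tau|^{2(v_{S,m}(\Phi)+s\mu_{S,m}+|m|-1)}\]
is integrable near $0$. This gives \eqref{val}.

As $\Gamma$ is non-degenerate, we have $\int_{U(\bC)}\omega^n>0$. By Theorem \ref{mult}(i), there is $c>0$ such that $\dim W_s\geq cs^n$ for large $s$. On the other hand, vanishing to order $e$ along $M$ imposes at most
\[\sum_{j<e}h^0\bigl(M,\cO(saD-jM)\bigr)\leq C\,e\,s^{n-1}\]
conditions. So there is $\delta>0$ such that, for all large $s$, some non-zero $\Phi\in W_s$ vanishes to order at least $e=\lceil\delta s\rceil$ along $M$. We fix $s$ so large that
\begin{equation}\label{large}
e\geq(n+2)C_0+1 ,
\end{equation}
and we multiply $\Phi$ by an integer so that it is a section of $\cO(sa\cD-e\cM)$ on $\cB$.

The existence of $\Phi$ also bounds $\mu_{S,m}$ from below. There are finitely many strata, and $v_{S,m}(\Phi)\leq C|m|$ because $\Phi\neq0$. Hence \eqref{upper} and \eqref{val} give
\begin{equation}\label{twosided}
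|\mu_{S,m}|\leq C|m|\qquad\text{for all $S$ and $m$.}
\end{equation}

\subsection{The finite places}
Let $b\in U(F)$ with $\Phi(b)\neq0$, and let $v\nmid\Sigma$ be a finite place of $F$. Let $S$ and $m$ be as in Lemma \ref{good}(ii). The function $\phi=\Phi t^{sa}u^{-e}$ lies in the local ring of $\cB$ at the reduction of $b$, and $u$ is a unit at the generic point of $S$. By Lemma \ref{monomial} and \eqref{val},
\[\ord_v\phi(b)\geq sa|m|-s\mu_{S,m}-|m| .\]
Since $\lambda_{D,v}(b)=|m|\,l_v$ and $q_{b,v}=\mu_{S,m}l_v$, this reads
\begin{equation}\label{finite}
s\,q_{b,v}\geq\log|\Phi(b)|_v+e\lambda_{M,v}(b)-\lambda_{D,v}(b).
\end{equation}

\subsection{The archimedean places}\label{arch}
Fix any complex embedding of $k$. We want the analogue of \eqref{finite}, with a loss which does not depend on $s$. This requires a lower bound for $g$, which does not follow from plurisubharmonicity alone. We work in finitely many coordinate charts, on relatively compact subsets which still cover $B(\bC)$.

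\begin{lem}\label{mean}
Let $\psi$ be a holomorphic function on the complement of $D$ in a chart, such that $|\psi|^2e^{-2sg}$ is integrable. Then $|\psi|e^{-sg}\leq C|t|^{-n}$ on the relatively compact subset, where $C$ may depend on $\psi$ and $s$.
\end{lem}

\begin{proof}
Let $x\notin D$. There is a ball $\Omega$ of centre $x$ and radius $r\geq C^{-1}|t(x)|$ which is contained in the chart and disjoint from $D$. We rescale it to the unit ball. In what follows, all constants are independent of $x$.

Trivialise the primitive part of $\bV$ on $\Omega$ by flat sections, and give it the Hodge norm at $x$. Let $\Pi$ be the projector onto the Hodge component of type $(-1,0)$. By the Schwarz lemma for period maps \cite[\S3]{Sch73}, the Higgs field is uniformly bounded on $\frac12\Omega$. Hence the Hodge norms on $\frac12\Omega$ are uniformly equivalent, and $\Pi$ and $d\Pi$ are uniformly bounded there.

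Write $\theta=\sum\theta_p\,dx_p$. The form $\theta+\bar\theta$ is closed, so $\bar\partial_l\theta_p=\partial_p\overline{\theta_l}$. Moreover $\Pi\theta_p=\theta_p$ and $\Pi\overline{\theta_l}=0$. Therefore
\[\bar\partial_l\theta_p=(\bar\partial_l\Pi)\theta_p+\Pi\,\partial_p\overline{\theta_l}=(\bar\partial_l\Pi)\theta_p-(\partial_p\Pi)\overline{\theta_l},\]
so that $|\bar\partial\theta_p|\leq C|\theta|$ for all $p$. The interior $L^{p'}$ estimates for $\bar\partial$, iterated with the Sobolev embedding, then bound the supremum of $|\theta|$ on $\frac14\Omega$ by a constant times its $L^2$ norm on $\frac12\Omega$.

By Theorem \ref{hodge}(ii), the square of this $L^2$ norm is at most a constant times $r^{2-2n}$ times the mass of $T$ on the original ball. This is uniformly bounded, by Lelong's monotonicity formula. Thus $\omega$ is uniformly bounded on $\frac14\Omega$.

It follows that $\omega$ has a uniformly bounded potential on $\frac18\Omega$. In other words, $g=\operatorname{Re}\chi+O(1)$ there, with $\chi$ holomorphic. The mean value inequality for $\psi e^{-s\chi}$, in the original coordinates, gives $|\psi(x)|e^{-sg(x)}\leq Cr^{-n}$.
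\end{proof}

Now put $\phi=\Phi t^{sa+2}u^{-e}$, which is holomorphic on a chart. Let $P$ be a prime divisor on a modification, whose centre meets the chart. If the centre is not contained in $D$, then $\ord_P\varphi=0$. Otherwise its generic point lies on a stratum $S$; put $m_j=\ord_Pt_j$. Lelong numbers can only increase under restriction. Restricting to a general disc transverse to $P$, we obtain
\[\ord_P\varphi\leq a|m|-\mu_{S,m}\leq C|m|,\]
by Theorem \ref{hodge}(i), Lemma \ref{good}(i) and \eqref{twosided}. On the other hand, Lemma \ref{monomial} and \eqref{val} give
\[\ord_P\phi\geq sa|m|-s\mu_{S,m}+|m|\geq s\ord_P\varphi+|m| .\]
So $\ord_P\phi\geq(1+\eta)s\ord_P\varphi$ for some $\eta>0$ independent of $P$.

By Theorem \ref{mult}(ii), the function $|\Phi t^2u^{-e}|^2e^{-2sg}$ is locally integrable. We apply Lemma \ref{mean}, after shrinking the chart slightly, and find for every archimedean $v$
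\begin{equation}\label{infinite}
s\,q_{b,v}\geq\log|\Phi(b)|_v+e\lambda_{M,v}(b)-(n+2)\lambda_{D,v}(b)-O(1).
\end{equation}

The same argument applies with $s=1$ to a large power of $t$ in place of $\phi$. Together with \eqref{upper}, it shows that $|g|\leq C(\lambda_D+1)$. Combining this with \eqref{twosided} and \eqref{hD}, we get
\begin{equation}\label{bound}
|q_b^\Sigma(z)|\leq C\bigl(h(b)+1\bigr)\qquad\text{for all }b\in U(\bar k).
\end{equation}

\subsection{End of proof}
As $\Phi$ is a section of $\cO(saD-eM)$, at the places above $\Sigma$ we have
\[0\geq\log|\Phi(b)|_v+e\lambda_{M,v}(b)-sa\lambda_{D,v}(b)-O(1).\]
Add these inequalities to \eqref{finite} and \eqref{infinite}, with the weights $n_v$. The terms $\log|\Phi(b)|_v$ cancel by the product formula. Using \eqref{hD} and \eqref{large}, we obtain
\begin{equation}\label{single}
s\,q_b^\Sigma(z)\geq e\,h(b)-(n+2)h_D(b)-sa\,m_\Sigma(b)-O(1)\geq h(b)-sa\,m_\Sigma(b)-O(1)
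\end{equation}
for all $b\in U(\bar k)$ with $\Phi(b)\neq0$.

We now let $z$ vary. Applied to the vectors of a basis of $\Gamma_\bR$ and to their pairwise sums, \eqref{bound} bounds every coefficient of the form $q_b^\Sigma$. Hence, for unit vectors $z$ and $z'$,
\[|q_b^\Sigma(z')-q_b^\Sigma(z)|\leq C\,|z'-z|\,\bigl(h(b)+1\bigr).\]
So \eqref{single} remains true, with the same $\Phi$ and with $\frac12h(b)$ in place of $h(b)$, for all $z'$ in a neighbourhood of $z$. Finitely many such neighbourhoods cover the unit sphere. Let $U'$ be the complement in $U$ of the zero loci of the corresponding functions $\Phi$. This proves (a).

For (b), let $b$ have degree at most $R$ and satisfy $m_\Sigma(b)\leq R$, and let $v\mid\Sigma$ be a place of $k(b)$. There are finitely many possibilities for the local field $k(b)_v$. Since $n_v\geq1/R$, the point $b$ lies in the compact subset of $U(k(b)_v)$ where $\lambda_{D,v}\leq R^2$. By Lemma \ref{const}, the forms $q_{b,v}$ therefore range over a finite set. Together with (a), this gives
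\[q_b(z)\geq\bigl(\epsilon\,h(b)-C_R\bigr)|z|^2\]
whenever $q_b(z)$ is defined. By Northcott's theorem, $\frac\epsilon2h(b)>C_R$ for all but finitely many of these points $b$. For such $b$, the relation $z_b=0$ implies that $q_b(z)$ is defined and zero, hence that $z=0$. \qed

\subsection{Remark}\label{rmk}
The term $m_\Sigma$ reflects a real gap in what is known. At a place above $\Sigma$, the monodromy at $b$ is governed by operators of the form $m_0N_0+\sum m_jN_j$, where $N_0$ comes from a component of the special fibre of a model of $B$. The operator $N_0$ has no counterpart in Hodge theory, so the argument for \eqref{twosided} does not apply to it.

For points of bounded degree, one would remove the condition $m_\Sigma(b)\leq R$ from Theorem \ref{open}(b) by proving \eqref{finite} at these places up to an error $o(\lambda_{D,v})+O(1)$. We have not proved this. Theorem \ref{density} avoids the difficulty, because the points which are very close to $D$ at a fixed place have small density.

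\begin{thebibliography}{BCGT26}

\bibitem[BCGT26]{BCGT26} F. Barroero, L. Capuano, T. Ge and F. Tropeano, \emph{Degeneracy loci and unlikely intersections in abelian schemes}, arXiv:2610.06518.

\bibitem[Bei87]{Bei87} A. Beilinson, \emph{Height pairing between algebraic cycles}, in: $K$-theory, arithmetic and geometry, Lecture Notes in Math. 1289, Springer, 1987.

\bibitem[BBJ21]{BBJ21} R. Berman, S. Boucksom and M. Jonsson, \emph{A variational approach to the Yau--Tian--Donaldson conjecture}, J. Amer. Math. Soc. 34 (2021).

\bibitem[BHJ17]{BHJ17} O. Biesel, D. Holmes and R. de Jong, \emph{N\'eron models and the height jump divisor}, Trans. Amer. Math. Soc. 369 (2017).

\bibitem[Blo84]{Blo84} S. Bloch, \emph{Height pairings for algebraic cycles}, J. Pure Appl. Algebra 34 (1984).

\bibitem[BLR90]{BLR90} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BBHJ22]{BBHJ22} A. Botero, J. I. Burgos Gil, D. Holmes and R. de Jong, \emph{Chern--Weil and Hilbert--Samuel formulae for singular hermitian line bundles}, Doc. Math. 27 (2022).

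\bibitem[BBL16]{BBL16} M. Bright, T. Browning and D. Loughran, \emph{Failures of weak approximation in families}, Compos. Math. 152 (2016).

\bibitem[BP19]{BP19} P. Brosnan and G. Pearlstein, \emph{Jumps in the Archimedean height}, Duke Math. J. 168 (2019).

\bibitem[DX24]{DX24} T. Darvas and M. Xia, \emph{The volume of pseudoeffective line bundles and partial equilibrium}, Geom. Topol. 28 (2024).

\bibitem[GZ24]{GZ24} Z. Gao and S.-W. Zhang, \emph{Heights and periods of algebraic cycles in families}, arXiv:2407.01304.

\bibitem[Ge24]{Ge24} T. Ge, \emph{Intersecting subvarieties of abelian schemes with group subschemes I}, arXiv:2411.16108.

\bibitem[Hab09]{Hab09} P. Habegger, \emph{Intersecting subvarieties of abelian varieties with algebraic subgroups of complementary dimension}, Invent. Math. 176 (2009).

\bibitem[Hai90]{Hai90} R. Hain, \emph{Biextensions and heights associated to curves of odd genus}, Duke Math. J. 61 (1990).

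\bibitem[Hai13]{Hai13} R. Hain, \emph{Normal functions and the geometry of moduli spaces of curves}, in: Handbook of moduli, vol. I, International Press, 2013.

\bibitem[Kah24]{Kah24} B. Kahn, \emph{Refined height pairing}, Algebra Number Theory 18 (2024).

\bibitem[KL24]{KL24} B. Kahn and L. Liu, \emph{A specialisation theorem for Lang--N\'eron groups}, preprint, 2024.

\bibitem[Kis99]{Kis99} M. Kisin, \emph{Local constancy in $p$-adic families of Galois representations}, Math. Z. 230 (1999).

\bibitem[Lea90]{Lea90} D. Lear, \emph{Extensions of normal functions and asymptotics of the height pairing}, thesis, University of Washington, 1990.

\bibitem[Pea06]{Pea06} G. Pearlstein, \emph{$\mathrm{SL}_2$-orbits and degenerations of mixed Hodge structure}, J. Differential Geom. 74 (2006).

\bibitem[PP19]{PP19} G. Pearlstein and C. Peters, \emph{Differential geometry of the mixed Hodge metric}, Comm. Anal. Geom. 27 (2019).

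\bibitem[Pey95]{Pey95} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).

\bibitem[RS22]{RS22} D. R\"ossler and T. Szamuely, \emph{A generalization of Beilinson's geometric height pairing}, 2022.

\bibitem[Sch73]{Sch73} W. Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. 22 (1973).

\bibitem[Sch94]{Sch94} A. Scholl, \emph{Height pairings and special values of $L$-functions}, in: Motives, Proc. Sympos. Pure Math. 55, part 1, Amer. Math. Soc., 1994.

\bibitem[Scz12]{Scz12} P. Scholze, \emph{Perfectoid spaces}, Publ. Math. IH\'ES 116 (2012).

\bibitem[SGA1]{SGA1} A. Grothendieck et al., \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[Sil83]{Sil83} J. Silverman, \emph{Heights and the specialization map for families of abelian varieties}, J. reine angew. Math. 342 (1983).

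\bibitem[SZ85]{SZ85} J. Steenbrink and S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. 80 (1985).

\bibitem[Tat83]{Tat83} J. Tate, \emph{Variation of the canonical height of a point depending on a parameter}, Amer. J. Math. 105 (1983).

\bibitem[Won14]{Won14} W. P. Wong, \emph{On the average value of the canonical height in higher dimensional families of elliptic curves}, Acta Arith. 166 (2014).

\end{thebibliography}
\end{document}
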